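# Approximating Tree Edit Distance in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *tree edit distance* of two ordered labeled trees is the least number of node insertions, deletions, and relabelings that turn one into the other. The fastest known $(1+\epsilon)$-approximation takes quadratic time, the fastest known constant approximation takes time $O(n^{1.99})$, and the best known factor in near-linear time is polylogarithmic. Our main result is a randomized algorithm that approximates tree edit distance within a factor $1+o(1)$ in time $n^{1+o(1)}$, for all trees and all values of the distance.

Our algorithm resembles the window framework of Boroujeni, Ehsani, Ghodsi, HajiAghayi, and Seddighin, in which a few pairs of windows are measured and the others are estimated by the triangle inequality. We follow the refinement strategy of a recent approximation scheme for strings. Our main structural results are a sharp triangle inequality for splicing tree alignments and a rigidity lemma. Together they place a near-optimal alignment, at almost every scale, next to one of a few candidates that can be computed in advance.

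## 1 Introduction

The *tree edit distance* is the standard way to compare hierarchical data such as RNA secondary structures, XML documents, and parse trees. For two rooted ordered forests $F$ and $G$ with labeled nodes, $\mathsf{ted}(F,G)$ is the least number of operations that turn $F$ into $G$. An operation relabels a node, deletes a node and puts its children in its place, or undoes such a deletion. When every tree is a single node, this is the edit distance of strings.

Tai [17] gave the first polynomial algorithm. The running time later fell to $O(n^3)$ [7] and then to $O(n^{2.686})$ [11]. A truly subquadratic exact algorithm would refute SETH already for strings [3], so large inputs call for approximation.

For strings, Andoni, Krauthgamer, and Onak [1] obtained a polylogarithmic factor in near-linear time. Boroujeni *et al.* [4] obtained a constant factor in truly subquadratic quantum time. They cut the strings into windows, measure a few pairs of windows, infer the other distances from the triangle inequality, and assemble the answer by dynamic programming. This idea led to classical constant approximations in subquadratic [6] and near-linear [2] time. Recently Mao and Rubinstein [10] reached the factor $1+\epsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$, and a preprint of OpenAI [12] reaches it in time $n^{1+o(1)}$.

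Much less is known for trees, as Table 1 shows. Mao and Rubinstein leave it to future work to beat quadratic time for the factor $1+\epsilon$. Hu, Kociumaka, Nogler, and Saha [9, Question 1] ask for the best factor achievable in near-linear time, and prove a polylogarithmic bound. In this work we settle both questions.

| Factor | Running time | Reference |
|---|---|---|
| $1+\epsilon$ | $\widetilde O(n^2)$ | [5] |
| $3+\epsilon$ | $O(n^{1.99})$ | [15] |
| $O(\sqrt n)$ | $\widetilde O(n)$ | [5] |
| $(\log n)^{O(1/\delta)}$ | $O(n^{1+\delta})$ | [9] |
| $1+o(1)$ | $n^{1+o(1)}$ | Theorem 7.3 |

*Table 1: Approximation algorithms for tree edit distance.*

Our work is closest to [9] and [12]. We use the algorithm of [9] as a black box for our first estimates. Windows made of two intervals appear in [9, 15], and [9] also has to thin out their quadratically many positions.

The plan of our refinement step is due to [12]. This includes averaged cost proxies, predicting shifts from accumulated cost, stopping when a length difference explains the cost, shared samples, online prediction with an entropy regularizer, and the way recursive calls are counted. We use no theorem of [12] and prove the versions we need. The observation that alignments are nearly straight at most scales is from [10], and is a form of coarse differentiation [8]. Our prediction rule is the optimistic rule of [13] with the second-order correction of [16]. What is new is the geometry that makes this plan work for trees, mainly Lemmas 3.4, 4.3, and 5.1.

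## 2 Our Results and Techniques

We write each forest as a string of parentheses, two per node, and let $n$ be the total length.

**Theorem 7.3 [restated].** *There is a randomized algorithm that runs in time $n^{1+O(\log\log\log n/\log\log n)}$ and, with probability at least $1-1/n$, outputs a number between $\mathsf{ted}(F,G)$ and $(1+1/\log\log n)\,\mathsf{ted}(F,G)$.*

This section is informal until Section 2.4. The proofs are in Sections 3–7.

### 2.1 Windows of a Tree

We cut $F$ recursively into windows, with branching factor about $b$ and depth $D$. A window has one or two intervals, since the two parentheses of a node may be far apart. A *state* is a window together with intervals of $G$ to match it to. The algorithm solves the following problem repeatedly.

> **Window Estimation**
>
> **Input:** an oracle that approximates the cost of every state within a factor $a$.
>
> **Output:** such an oracle with factor $1+o(a)$.

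As in the metric estimation algorithms of [4], nearby states follow a common *leader*, whose estimate passes to them by the triangle inequality. Our followers are much closer to their leader than their cost, so the factor $3$ of [4] does not arise. Even this small loss would add up over $D$ levels, so each follower learns its own correction over $T\ll D$ rounds.

### 2.2 Locating the Alignment

Since $T\ll D$, an improvement must climb many levels in one round, and an entry can afford only about $b$ calls to the current round. We therefore choose among alignments of the children by sampling. This is sound only if there are few candidates. Trees present three obstacles.

- The two intervals of a window can shift independently, which squares the number of states. We show that only linearly many pairs of shifts can match a noticeable fraction of the nodes joining the intervals. For the other pairs we delete these nodes.
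- Moving an endpoint by one can change the cost by $3$, while the prediction of shifts needs the constant $1$. Our splicing inequality recovers the constant $1$, up to a term that is charged only once to each node of $G$.
- Accumulated cost gives one equation for the two shifts at a cut. We place short stretches of nested nodes, called *anchors*, at random offsets beside the cuts. Two images of an anchor must be nested in $G$, and this supplies the missing constraint.

**Lemma 5.1 [restated informally].** *Some near-optimal alignment lies next to one of a few computable candidates at all but a small fraction of its windows, where windows are weighted by cost.*

### 2.3 Improving the Factor via Bootstrapping

We start from the oracle of [9] and apply window estimation $O((\log\log n)^2)$ times. No table is computed in full. An entry is evaluated only when another entry asks for it.

### 2.4 Parameters

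Logarithms are binary. We assume that both forests are nonempty and that $n$ exceeds an absolute constant. Put

$$\ell=\lceil\log\log n\rceil,\quad b=\lceil(\log n)^{1/20}\rceil,\quad D=\lceil\log_b n\rceil,\quad n_d=b^{D-d},\quad T=\lceil D/\ell^5\rceil,$$

$$\Gamma=2^{\ell^3},\quad \kappa=\ell^{-2},\quad \eta=\ell^{10},\quad \mu=\ell^{-17},\quad \nu=\ell^{-24}.$$

Then $D=\Theta(\log n/\ell)$, $b^6\le\sqrt D$, and $b$ exceeds every fixed power of $\ell$. Every approximation factor $a$ below is at most $2^{O(\ell^2)}$, so $\Gamma$ exceeds every fixed power of $a\log n$.

## 3 Windows

In this section we define windows, divide them, and prove two triangle inequalities.

A node $u$ has parentheses at positions $u^-<u^+$, which are *partners*. Its *span* is $u^+-u^-+1$. A set *contains* $u$ if it contains both positions. The interval $(p,p']$ consists of the positions $p+1,\dots,p'$, and we call the boundaries $p,p'$ *points*. A point $p$ is *inside* $u$ if $u^-\le p<u^+$.

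Two nodes of a forest are nested or disjoint. Hence the graph in the following statement is outerplanar, and the statement follows.

$(\star)$ *Among any $K$ disjoint intervals of a forest, at most $2K$ pairs are joined by a node.*

### 3.1 States and Costs

**Definition 3.1.** A *frame* of depth $d\le D$ consists of one or two disjoint nonempty intervals of $F$, each of length at most $2n_d$. Their union must be closed under taking partners, and no endpoint may be inside a node of span at most $n_d$. If there are two intervals, the nodes that join them form the *spine*, which must be nonempty. A *half* is one interval of a two-interval frame, tagged with that frame. A *window* is a frame or a half.

If the two intervals touch, we treat their common endpoint as two points. Spine nodes have span greater than $n_d$. We write $o(Y)$ for the number of parentheses of a window $Y$ whose partners are outside $Y$.

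A *state* is a pair $x=(Y,q)$, where the *target* $q$ is a nondecreasing map from the endpoints of $Y$ to points of $G$. There are $n^{O(1)}$ states. For an interval $I=(p,p']$ of $Y$, put $q(I)=(q(p),q(p')]$, and let $q(Y)$ be the union of these intervals. The *shift* at $p$ is $q(p)-p$. We put $z(x)=|q(Y)|-|Y|$.

A *matching* of $x$ is a set of pairs $(u,v)$, with $u$ contained in $Y$ and $v$ a node of $G$, such that $u^\pm\mapsto v^\pm$ is a strictly increasing map that sends positions of each interval $I$ into $q(I)$. Its cost is $|Y|+|q(Y)|$, minus $4$ for every pair with equal labels and $2$ for every other pair. Thus every unmatched parenthesis costs $1$.

Let $c(x)$ be the least cost of a matching. By Tai's characterization [17], the state that consists of all of $F$ and all of $G$ has cost $2\,\mathsf{ted}(F,G)$.

**Lemma 3.2.** *The cost $c(Y,q)$ is at least $o(Y)$ and at least $\sum_I\big||q(I)|-|I|\big|$. A two-interval frame costs at most the sum of its halves. Moreover,*
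$$c(Y,q)\le c(Y,q')+3\|q-q'\|_1.$$

*Proof.* The lower bounds count unmatched parentheses, and matchings of the halves can be united. For the last claim, take a matching for $q'$ and drop every pair with a parenthesis that leaves its interval. Each lost position changes the cost by at most $4-1$, and each gained position by $1$. ∎

### 3.2 Dividing a Window

A *layout* consists of a *scale* $\lambda$, which is a power of two in $[1,4n]$, and an *offset* $\iota\in\{1,\dots,b^2\}$. Put $h=\lceil b\lambda/D\rceil$. Given a layout, we divide a frame of depth $d<D$ as follows, where $m=n_{d+1}$.

1. Call a point *free* if it is inside no node of span at most $m$. The endpoints of the frame are free, and consecutive free points are at most $m$ apart. Cut each interval at free points into blocks of length at most $2m$, all but the last of length at least $m$.

2. Call a parenthesis *external* if its partner is in another block. Group the external parentheses of a block by the block of their partners. Since nodes do not cross, each group is consecutive among them. Cut the block just before every group but the first. Two pieces that hold partner groups form a frame. A block without external parentheses is a frame by itself.

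3. Consider a resulting two-interval frame with $S$ spine nodes. If $S\le5b^2h$, call it *light*. Otherwise, cutting just before $u^-$ and just after $u^+$ for four spine nodes $u$, divide it into five nested frames with spine sizes
$$\iota h,\quad h,\quad S-2(\iota+1)h,\quad h,\quad \iota h.$$
The first and last are *light*, the second and fourth are *anchors*, and the third is a *core*.

**Lemma 3.3.** *This partitions the frame into $O(b)$ frames of depth $d+1$. Light frames have at most $5b^2h$ spine nodes, and anchors and cores have at least $h$. For fixed $\lambda$, the anchors of all offsets are pairwise disjoint.*

*Proof.* There are $O(b)$ blocks, so $(\star)$ bounds the number of frames. Every cut in Steps 2 and 3 is next to a parenthesis whose partner is outside the interval being cut. Such a cut is inside no node contained in that interval. So it separates no such node, and it is free. The other claims follow from the sizes in Step 3. ∎

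These frames are the *children* of the frame. A child is *crossing* if it meets both intervals of its parent. The children of a half are the children of its frame that lie in it, together with the halves of crossing children that lie in it. In both cases, every node contained in a window is contained in one of its children.

A *division* of $Y$ is obtained from its children by replacing some two-interval frames by their halves. The *standard division* replaces exactly the light ones. The endpoints of the children are the *cut points*.

An *assignment* is a nondecreasing map $s$ from the cut points to points of $G$. It gives a target to $Y$ and to each window $Y_i$ of a division. We denote these states by $(Y,s)$ and $(Y_i,s)$. Let $\mathrm{br}(s)$ count the nodes of $G$ that are *broken*, that is, contained in $s(Y)$ but in no $s(Y_i)$. Finally, put
$$\mathrm{conn}(q,s)=3\sum_{p\text{ endpoint of }Y}|q(p)-s(p)|.$$

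### 3.3 Splicing

Fix a division and two assignments $s,s'$ that agree at the endpoints of $Y$. Let $p\le p'$ be cut points such that every $Y_i$ is contained in $A=Y\cap(p,p']$ or disjoint from it. We call these data a *splice into $s$*. For a function $f$ on states, the *$f$-value* of the splice is

$$\sum_{Y_i\subseteq A}f(Y_i,s')+\sum_{Y_i\not\subseteq A}f(Y_i,s)+\mathrm{pen},$$

where

$$\mathrm{pen}=|s(A)|-|s'(A)|+4\cdot\#\{\text{nodes contained in }s'(A)\text{ but not in }s(A)\}.$$

For $s'=s$, the value is just $\sum_i f(Y_i,s)$.

**Lemma 3.4.** *The $c$-value of a splice into $s$ is at least $c(Y,s)$. Moreover,*
$$\mathrm{pen}\le|s(p)-s'(p)|+|s(p')-s'(p')|+2\,\mathrm{br}(s).$$

*Proof.* Take optimal matchings of the states in the splice. From those inside $A$, drop the pairs whose node of $G$ is not contained in $s(A)$. The union is a matching of $(Y,s)$, and $\mathrm{pen}$ pays for the change in length and for the dropped pairs.

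Put $O=s'(A)\setminus s(A)$ and $O'=s(A)\setminus s'(A)$. Then $|O|+|O'|\le|s(p)-s'(p)|+|s(p')-s'(p')|$. Among the nodes counted in $\mathrm{pen}$, let $t_j$ have exactly $j$ parentheses in $O$. We have $t_1+2t_2\le|O|$, so
$$\mathrm{pen}=|O'|-|O|+4t_1+4t_2\le|O'|+|O|+2t_1.$$
Each of the $t_1$ nodes has one parenthesis in $s(A)$ and one in $s(Y)\setminus s(A)$, so it is broken. ∎

## 4 Leaders and Plans

An *$a$-estimator* is an integer function $U$ on states such that $c\le U\le ac$, $U(Y,q)\le|Y|+|q(Y)|$, and $U=c$ whenever $c\le\log n$. In Sections 4–6 we fix an $a$-estimator $U$. In this section we use it to group the states and to compute candidate assignments.

### 4.1 A Proxy for the Cost

For a layout of scale $\lambda$, call an assignment *$R$-close to $q$* if two conditions hold. Its values are multiples of $\max(1,\lambda/\Gamma^2)$. And on each interval of $Y$, its shifts are within $R$ of the shift of $q$ at the left endpoint.

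Put $P_0=U$. Let $P_t(Y,q)$ be the minimum of $U(Y,q)$ and of
$$\mathrm{conn}(q,s)+(P_{t-1}\text{-value of a splice into }s).$$
Here we range over all layouts, all divisions, and all splices of assignments that are $\Gamma^2\lambda$-close to $q$. At depth $D$ there are none. The *proxy* is
$$P=\frac1T\sum_{t=0}^{T-1}P_t,\qquad\text{and we put}\qquad P^+(Y,q)=P(Y,q)+o(Y).$$

**Lemma 4.1.** *We have $c\le P\le U$. For each of the splices above,*
$$P(Y,q)\le(P\text{-value of the splice})+\mathrm{conn}(q,s)+U(Y,q)/T.$$

*Proof.* Lemmas 3.2 and 3.4 give $c\le P_t\le U$ by induction. For the inequality, average the defining bound on $P_t(Y,q)$ over $t=1,\dots,T$. This average of $P_t(Y,q)$ is at least $P(Y,q)-P_0(Y,q)/T$. ∎

### 4.2 Cells

The *weight* $w(x)$ is the least power of $1+\nu$ that is at least $P(x)$, or $0$ if $P(x)=0$. Positive weights are at least $1$. If $x=(Y,q)$ has weight $w>0$, its *leader* $\bar q$ is obtained by rounding $q$ down to multiples of $\lceil\nu w\rceil$. Thus $\|q-\bar q\|_1\le4\nu w$.

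The states with the same $Y$, $w$, and $\bar q$ form a *cell*. A cell, and each of its states, is *live* if the following hold.

- The depth is less than $D$, and $\big||\bar q(I)|-|I|\big|\le2w$ for each interval $I$ of $Y$.
- If $Y$ has two intervals, let $\tau_1,\tau_2$ be the shifts of $\bar q$ at their left endpoints. Then at least a $\kappa$ fraction of the spine nodes $u$ are *supported*: some node $v$ of $G$ has $|v^--u^--\tau_1|\le2w$ and $|v^+-u^+-\tau_2|\le2w$.

States of weight $0$ are not live.

Choose independent uniform offsets $\iota_d$, one for each depth. The proxy does not depend on them. A live cell of depth $d$ uses the layouts $(\lambda,\iota_d)$ with $w/\Gamma\le\lambda\le2w$, of which there are $O(\ell^3)$. The *assignments of the cell* are those that are $2w$-close to $\bar q$. They are $\Gamma^2\lambda$-close to every target in the cell, and they allow $\Gamma^{O(1)}$ values at each cut point.

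**Lemma 4.2.** *Fix a live cell of weight $w$, one of its layouts, a window $Y'$ of a division, and a weight $w'\le2w$. As $s$ ranges over the assignments of the cell, the states $(Y',s)$ meet at most $(w/w')\,\ell^{O(1)}$ live cells of weight $w'$.*

*Proof.* Leaders lie on a grid of spacing at least $\nu w'$. Each left endpoint of such a leader lies in a range of length $O(w)$. Given it, the right endpoint lies in a range of length $O(w')$. This settles the case of one interval.

For two intervals, fix a spine node $u$. The parentheses of a node that supports $u$ lie in two fixed ranges of length $O(w)$. Cut $G$ into blocks of length $\lceil w'\rceil$. By $(\star)$, such nodes occupy only $O(w/w')$ pairs of blocks, equal blocks included. Each pair confines all four endpoints of the leader to ranges of length $O(w')$. So $u$ is supported in $O(\nu^{-4}w/w')$ of the cells in question. Each of these cells supports a $\kappa$ fraction of the spine, so there are $O(\kappa^{-1}\nu^{-4}w/w')$ of them. ∎

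### 4.3 Rigidity

Fix a live cell with window $Y$, depth $d$, and weight $w$, and fix one of its layouts. Put
$$\rho=\nu^2w/b,\qquad\theta=\kappa^2\rho/114.$$
An assignment is *straight* if, on each interval of $Y$, it is within $\rho/2$ of the linear interpolation of its two end values.

Let $Z$ be $Y$ or, if $Y$ has two intervals, one of its halves. Let $Z_1,Z_2,\dots$ be the standard division of $Z$. We consider the assignments of the cell restricted to $Z$. A *slope* is a multiple $\sigma$ of $1/\Gamma$ with $|\sigma|\le1-\kappa/2$. We call $s$ *$\sigma$-taut on $Z$* if the following hold.

- **(T1)** Every splice into $s$ has $P$-value at least $\sum_iP(Z_i,s)-\theta$.
- **(T2)** $\sum_i|z(Z_i,s)-\sigma P^+(Z_i,s)|\le\theta$.
- **(T3)** $\mathrm{br}(s)\le\theta$.
- **(T4)** Let $(L,R)$ be an anchor among the $Z_i$. For more than half of its spine nodes $u$, some node $v$ has $v^-\in s(L)$ and $v^+\in s(R)$, with $v^--u^-$ within $\theta$ of the shifts at both ends of $L$, and $v^+-u^+$ within $\theta$ of the shifts at both ends of $R$.

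**Lemma 4.3.** *Suppose that $n_{d+1}>5w$. If $s$ and $s'$ are $\sigma$-taut on $Z$ and agree at the endpoints of $Z$, then they differ by at most $\rho$ at every cut point of $Z$.*

*Proof.* Put $\delta=s-s'$, and let $p\le p'$ be cut points that define a splice with set $A$. Apply (T1), (T3), and Lemma 3.4 in both directions. They show that the sums of $P$ over the windows in $A$, under $s$ and under $s'$, differ by at most $|\delta(p)|+|\delta(p')|+3\theta$. The same holds for $P^+$. The corresponding sums of $z$ differ by exactly $\delta(p')-\delta(p)$. So (T2) gives

$$|\delta(p')-\delta(p)|\le(1-\kappa/2)\big(|\delta(p)|+|\delta(p')|\big)+5\theta.\tag{1}$$

Let $(L,R)$ be an anchor among the $Z_i$, and let $p,p'$ be its two outer endpoints or its two inner endpoints. They define a splice, since otherwise the spine of another window would cross the spine of the anchor.

By (T4), some spine node $u$ has a witness $v$ for $s$ and a witness $v'$ for $s'$. We claim that $v^-<v'^+$ and $v'^-<v^+$.

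- If $L$ and $R$ lie in different intervals of $Z$, then both witnesses open in the first interval of $s(Z)=s'(Z)$ and close in the second.
- Otherwise all four displacements are within $2w+\theta$ of one number, while $u^+-u^-\ge n_{d+1}>5w$.

So $v$ and $v'$ are nested or equal, and $(v^--v'^-)(v^+-v'^+)\le0$. The two factors are within $2\theta$ of $\delta(p)$ and $\delta(p')$, respectively. Therefore
$$|\delta(p)|+|\delta(p')|\le|\delta(p')-\delta(p)|+8\theta.$$
Together with (1), this gives $|\delta|\le26\theta/\kappa$ at every endpoint of an anchor. Every endpoint of a core is also an endpoint of an anchor.

Now let $p'$ be any cut point. Let $p\le p'$ be the last point of the same interval of $Z$ that is an endpoint of $Z$ or of a two-interval $Z_i$. Only one-interval windows lie between $p$ and $p'$, so (1) applies. It gives
$$\tfrac\kappa2|\delta(p')|\le2|\delta(p)|+5\theta\le57\theta/\kappa,$$
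and hence $|\delta(p')|\le\rho$. ∎

We can now define the *plans* of the cell. Consider each layout, each choice of values at the endpoints of $Y$, and each of the following properties:

- being straight;
- being $\sigma$-taut on $Y$, for a given slope $\sigma$;
- if $Y$ has two intervals, being $\sigma_1$-taut on the first half and $\sigma_2$-taut on the second, for given slopes.

If some assignment of the cell has these end values and this property, make the first such assignment a plan. There are $\Gamma^{O(1)}$ plans. Every state, live or not, also has a dummy plan $\bot$.

## 5 The Structure of an Optimal Matching

We now show that the plans capture a near-optimal solution almost everywhere.

**Lemma 5.1.** *Let $x_0$ be a state of cost $k$. There is a forest $\mathcal T$ of states, depending on the offsets, whose roots are either $x_0$ or its two halves. Every internal state $x=(Y,q)$ is live. Its children are the states of a division under an assignment $s_x$ of its cell, and $\mathrm{conn}(q,s_x)\le w(x)$. Moreover:*

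*(a) The sum of $P$ over the leaves and of $\mathrm{conn}(q,s_x)$ over the internal states is at most $(1+O(\kappa))k$.*

*(b) The internal states have total weight $O(aDk)$.*

*(c) Call an internal state $x$ regular if $s_x$ is within $\rho$ of a plan with the same layout and the weights of its children sum to at most $(1+3\nu)w(x)$. The irregular states have expected total weight at most $aDk\,\ell^{O(1)}/b$.*

We need one elementary inequality.

**Lemma 5.2.** *Give each vertex $y$ of a rooted forest a vector $\mathbf u(y)\in\mathbb R^2$, nonzero if $y$ is internal. For an internal vertex $y$ whose children have vectors $\mathbf u_i$, put*
$$m(y)=\sum_i|\mathbf u_i|,\qquad e(y)=\Big|\mathbf u(y)-\sum_i\mathbf u_i\Big|,\qquad\Delta(y)=m(y)-|\mathbf u(y)|+e(y).$$
*Let $\mathrm{dev}(y)$ be the sum of the distances of the $\mathbf u_i$ from the line $\mathbb R\,\mathbf u(y)$. Then $\Delta(y)\ge0$, $\mathrm{dev}(y)^2\le2m(y)\Delta(y)$, and*
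$$\sum_y\Delta(y)=\sum_{\text{leaves}}|\mathbf u|-\sum_{\text{roots}}|\mathbf u|+\sum_ye(y).$$

*Proof.* Let $t_i$ be the component of $\mathbf u_i$ along $\mathbf u(y)$. The squared distance of $\mathbf u_i$ from the line is $|\mathbf u_i|^2-t_i^2\le2|\mathbf u_i|(|\mathbf u_i|-t_i)$. Also $0\le\sum_i(|\mathbf u_i|-t_i)\le\Delta(y)$. Now apply Cauchy–Schwarz. The last identity telescopes. ∎

The rest of this section proves Lemma 5.1.

### 5.1 Construction

Let $x_0=(Y_0,q_0)$, and fix an optimal matching $M$. Extend $q_0$ to a nondecreasing map $\pi$ on all points of $Y_0$ such that $M$ sends each matched position $p$ into $(\pi(p-1),\pi(p)]$.

For a window $Y\subseteq Y_0$, keep the pairs of $M$ whose node of $F$ is contained in $Y$. Let $V(Y)$ be their cost as a matching of $(Y,\pi)$. We use two facts.

- **(V1)** On an interval of $Y$, the shifts of $\pi$ and the displacements of matched parentheses all lie within $V(Y)$ of each other. Indeed, each such difference is at most the number of parentheses of $Y$ and $\pi(Y)$ that $M$ leaves unmatched.
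- **(V2)** $V$ is additive over a partition into windows, except that each matched node that the partition separates adds at most $4$.

Call a state *stretched* if $P^+\le(1+\kappa)|z|$. Starting from $x_0$, we process each state as follows.

1. Replace a two-interval frame by its halves if $M$ matches less than a $\kappa$ fraction of its spine, or if one of its halves is stretched.
2. A resulting state is *negligible* if it has a parent, of scale $\lambda$, and $V<\lambda/\Gamma$. It is a leaf if it is negligible or if $P\le(1+2\kappa)V$.
3. Any other state $x$ is internal. Its scale $\lambda$ is the least power of two that is at least $V$. Let $s_x$ be $\pi$ rounded down to multiples of $\max(1,\lambda/\Gamma^2)$. Process the children for the layout $(\lambda,\iota_d)$, with targets given by $s_x$.

Rounding moves a point by at most $\lambda/\Gamma^2$. So the target of a non-negligible state is within $V/\Gamma$ of $\pi$, and its cost is at most $(1+12/\Gamma)V$. Such a state is a leaf in each of the following cases.

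- It is stretched, because $|z|\le c$.
- It has $V\le\log n$, because then its target equals $\pi$ and $U=c\le V$.
- It has depth $D$ and $V>\log n$, because then $|Y|\le4$ and $P\le|Y|+|q(Y)|\le V+8+4V/\Gamma$.

Thus an internal state has depth less than $D$ and satisfies
$$\log n<V<w\le4aV.$$
Neither it nor, if it has two intervals, either of its halves is stretched. By (V1), Lemma 3.2, and Step 1, it is live and $s_x$ is an assignment of its cell. The rounding bounds give $\mathrm{conn}(q,s_x)\le w$.

A *front* consists of the states of one depth together with the leaves of smaller depth. We show by induction on the depth that every front has total $V$ at most $(1+O(\kappa))k$. By the induction hypothesis, the scales of the earlier internal states sum to $O(Dk)$. So all rounding errors so far sum to $O(bDk/\Gamma^2)$.

Only Step 1 increases $V$, and the frames halved there have disjoint spines. In the first case of Step 1, the increase is $O(\kappa)$ per unmatched spine node, which is $O(\kappa k)$ in total.

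In the second case, the stretched half has $o\le\kappa|z|$, because $P\ge|z|$. Here $o$ is the size of the spine. These halves are leaves, so they are disjoint, and their values $|z|$ sum to at most $k$ plus the rounding errors. So their spines have total size at most $2\kappa k$. This completes the induction.

Part (b) follows from $w\le4aV$. A negligible leaf has $P\le2a\lambda/\Gamma$, where $\lambda$ is the scale of its parent. So the negligible leaves and the connection terms contribute $O(abDk/\Gamma)\le\kappa k$. This proves (a).

### 5.2 Weights of the Children

For an internal state put $\mathrm{err}=\mathrm{conn}+U/T$. These terms sum to $O(aDk/T)=O(ak\ell^5)$. By Lemma 4.1, the quantities
$$\sum_{\text{children }x_i}P(x_i)-P(x)+\mathrm{err}$$
are nonnegative. Their sum telescopes to $O(ak\ell^5)$. So the states at which this quantity exceeds $\nu w$ have total weight at most $ak\ell^{O(1)}$. At every other state, the weights of the children sum to at most $(1+\nu)^2w\le(1+3\nu)w$.

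It remains to bound the weight of the states at which $s_x$ is far from all plans. Call an internal state of depth $d$ *dense* if $n_{d+1}\le5w$, and *sparse* otherwise.

### 5.3 Dense States

If $s_x$ is straight, it is within $\rho$ of the straight plan with the same end values.

Apply Lemma 5.2 to the forest formed by the intervals of the states of $\mathcal T$, with $\mathbf u(I)=(|I|,z_I)$ and $z_I=|q(I)|-|I|$. Lengths add exactly, and $e$ comes only from rounding. Hence
$$\sum\Delta\le\sum_{\text{leaves}}|z_I|+\sum e=O(k).$$

An interval $I$ of an internal state, viewed as a one-interval window, is not stretched. It has $P^+\le3|I|+z_I$, so $|z_I|\le3|I|/\kappa$. The line $\mathbb R\,\mathbf u(I)$ therefore has slope $O(1/\kappa)$. Summing the vectors of the subintervals from left to right shows that $s_x$ is within $O(\mathrm{dev}(I)/\kappa)$ of an affine function on $I$, and so also of its own interpolation.

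If $x$ is dense and $s_x$ is not straight, then some interval has $\mathrm{dev}(I)=\Omega(\kappa\rho)$ and $m(I)=O(n_d+w)=O(bw)$. So $w\le b^3\ell^{O(1)}\Delta(I)$. These states have total weight at most $kb^3\ell^{O(1)}$.

### 5.4 Sparse States

Here we halve further frames, for the analysis only. Call a two-interval state of $\mathcal T$ other than a root *loose* if one of the following holds:

- it is light;
- $M$ leaves at least a third of its spine unmatched;
- it is a crossing child of a loose state.

The *parts* of a loose state are its two halves. Any other state is its own only part. If $Z$ is a part of an internal state, its *successors* are the parts of the children of that state that lie in $Z$. They form a division of $Z$. So the parts form a forest, and each of its fronts refines the previous one.

**Separated nodes.** Consider the two-interval children of parts that are halved among the successors. Their spines are pairwise disjoint.

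Since $\lambda>\log n\ge D$, we have $h\le2b\lambda/D$. So the light ones contribute $O(b^4V/D)$ spine nodes per internal state, and $O(b^4k)$ in all. Each of the others has a third of its spine unmatched, or has a stretched half. By Section 5.1, these contribute $O(k)$ spine nodes in all.

By (V2), every front of parts has total $V$ at most $K=O(b^4k)$. Since $o\le c$, its total $U$ and its total $P^+$ are $O(aK)$.

Call an internal state *exceptional* if the successors of one of its parts do not form the standard division. Then an anchor or a core is halved there, and it has at least $h\ge bV/D$ spine nodes. By the bound $O(k)$ above, exceptional states have total weight $O(aDk/b)$.

Now let $Z$ be a part of an internal state $x$, with successors $Z_i$. We evaluate all functions at the targets given by $\mathcal T$, and bound the total violation of each condition for tautness.

**Condition (T1).** Define $\mathrm{err}(Z)=\mathrm{conn}+U/T$ for the part $Z$, and put
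$$\mathrm{gap}(Z)=\sum_iP^+(Z_i)-P^+(Z)+\mathrm{err}(Z).$$
We have $\sum_io(Z_i)\ge o(Z)$. So Lemma 4.1 shows that $\mathrm{gap}(Z)\ge0$, and that every splice into $s_x$ for this division has $P$-value at least $\sum_iP(Z_i)-\mathrm{gap}(Z)$. The terms $\mathrm{err}$ sum to $O(aK\ell^5)$, and by telescoping so do the gaps.

**Condition (T2).** Apply Lemma 5.2 to the forest of parts, with $\mathbf u=(P^+,z)$. We have $|z|\le P^+$ and $e\le\mathrm{gap}+2\,\mathrm{err}$. Hence $\sum\Delta=O(aK\ell^5)$ and $\sum m=O(aKD)$. By Cauchy–Schwarz,
$$\sum\mathrm{dev}\le aK\sqrt D\,\ell^{O(1)}.$$
The part $Z$ is not stretched. So rounding $z(Z)/P^+(Z)$ toward zero to a multiple of $1/\Gamma$ gives a slope $\sigma$. For this slope,
$$\sum_i|z(Z_i)-\sigma P^+(Z_i)|\le\sqrt2\,\mathrm{dev}(Z)+m(Z)/\Gamma.$$

**Condition (T3).** Under $\pi$, a node of $G$ is broken at no more than one part. If it is broken, its parentheses count as unmatched in the values $V$ of the last front. So the numbers $\mathrm{br}(s_x)$ of all parts sum to $O(K)$, rounding included.

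**Condition (T4).** Suppose $x$ is not exceptional. Then $M$ matches more than $2h/3$ spine nodes of each anchor among the successors. Rounding excludes at most $2\lambda/\Gamma^2<h/6$ of their images. By (V1), condition (T4) holds whenever
$$\lambda/\Gamma^2+\sum_{\text{anchors }X\text{ among the successors}}V(X)\le\theta.$$
The state $x$ and its scale are determined by the offsets of smaller depths. Given these, Lemma 3.3 and (V2) show that the sum over anchors has expectation at most $V(x)/b^2$. So the left sides have expected total $O(Dk/b^2)$.

**Conclusion.** The four violations have expected total at most $(ab^4k\sqrt D+Dk/b^2)\ell^{O(1)}$. Since $w/\theta=b\,\ell^{O(1)}$, the states at which some violation exceeds $\theta$ have expected total weight at most
$$(ab^5k\sqrt D+Dk/b)\,\ell^{O(1)}\le aDk\,\ell^{O(1)}/b.$$
At every other sparse state that is not exceptional, $s_x$ is taut on each part. Then there is a plan with the same end values and the same slopes, and Lemma 4.3 puts it within $\rho$ of $s_x$.

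Adding the weight of the exceptional states and the bounds of Sections 5.2 and 5.3 proves (c). ∎

## 6 Window Estimation

In this section we turn the plans into better estimates. For each round $t=0,\dots,T$ we define a value $C_t$ for every live cell, and a value $W_t(x,\beta)$ for every state $x$ and each of its plans $\beta$. We write $C_t(x)$ for the value of the cell of $x$. Different entries use independent random choices.

Initially $C_0=w$ and $W_0=P$. If $x$ is not live, then $W_t(x,\bot)=P(x)$ in all rounds.

Fix a live cell with weight $w$ and leader $\bar q$. An *action* $\alpha$ consists of a layout and an assignment $s$ of the cell, a division, and a plan $\beta_i$ for each resulting state $x_i$. Its value is
$$H_t(q,\alpha)=\mathrm{conn}(q,s)+\sum_iW_t(x_i,\beta_i).$$

The *band* of a plan $\beta\ne\bot$ is the set of actions that have the layout of $\beta$ and satisfy $\|s-\beta\|_\infty\le\rho$ and $\sum_iw(x_i)\le(1+3\nu)w$. The band of $\bot$ is empty. A state $x'$ of an action is *heavy* if it is live and $\nu w/b\le w(x')\le2w$.

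### 6.1 Updating a Leader

Let $\beta\ne\bot$ be a plan and let $Y_i$ be a child in its layout. An *option* is the state $(Y_i,s)$ or, if $Y_i$ has two intervals, the pair of its halves. Here $s$ is any assignment of the cell within $\rho$ of $\beta$. Let $\omega_i(\beta)$ be the least total $P$ of an option.

A state $x'$ of an option has *score* $\min(P(x'),C_t(x'))$ if it is heavy and $w(x')\ge\nu\,\omega_i(\beta)$. Otherwise its score is $P(x')$. Let $y_i(\beta)\le\omega_i(\beta)$ be the least total score of an option, and put
$$B_t(\beta)=\mathrm{conn}(\bar q,\beta)+\sum_iy_i(\beta)+13\nu w.$$
We consider only the plans with $\sum_i\omega_i(\beta)\le2w$. With $Q=\ell^4/\nu^2$, the update is as follows.

1. For each layout and child, draw a uniform $\xi_i\in[0,1]$, shared by all plans.
2. Put $p_i(\beta)=\min(1,Q\,\omega_i(\beta)/w)$. Estimate each $B_t(\beta)$ by replacing $y_i(\beta)$ with $y_i(\beta)/p_i(\beta)$ if $\xi_i<p_i(\beta)$, and with $0$ otherwise.
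3. Let $\hat\beta$ be the plan with the least estimate, and compute $B_t(\hat\beta)$ exactly.
4. Set
$$C_t=\min\Big\{C_{t-1},\ \min_\alpha H_{t-1}(\bar q,\alpha)+12\nu w,\ B_t(\hat\beta)\Big\}.$$

The number of cells whose $C_t$ is needed in Step 2 is determined by $P$ and the $\xi_i$. If it exceeds $1/\nu$ times its expectation, or if no plan is considered, we skip Steps 2 and 3 and omit $B_t(\hat\beta)$.

### 6.2 Updating a Follower

Fix a state $x=(Y,q)$ of the cell and a plan $\beta$. Let $j$ range over the pairs $(x',\beta')$ with $x'$ heavy that occur in the band. There are $\Gamma^{O(1)}$ of them. Put $w_j=w(x')$ and
$$r_t(j)=\big(W_t(x',\beta')-C_t(x')\big)-\big(W_{t-1}(x',\beta')-C_{t-1}(x')\big).$$

Let $f_t(\alpha)$ be $H_t(q,\alpha)$ with $W_{t-1}$ in place of $W_t$ at the states that are not heavy. Define
$$\hat f_t(\alpha)=f_t(\alpha)-\sum_{j\in\alpha}r_t(j),\qquad g_t(\alpha)=f_t(\alpha)+\sum_{j\in\alpha}\frac{\eta\,r_t(j)^2}{w_j}.$$
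The only values of round $t$ in $\hat f_t$ are those of leaders. In effect, it predicts that every follower moves as its leader does.

For a distribution on the band, let $\chi_j$ be the probability that the action contains $j$. Put $\Psi=\sum_j(w_j/\eta)\chi_j\ln\chi_j$. Draw $\alpha_t$ from a distribution that minimizes

$$\mathbb E\Big[\hat f_t+\sum_{\tau=1}^{t-1}g_\tau\Big]+\Psi,\tag{2}$$

and set

$$W_t(x,\beta)=\max\Big\{C_t-\mu w,\ \min\big\{W_{t-1}(x,\beta),\ C_t,\ \min_\alpha H_{t-1}(q,\alpha),\ f_t(\alpha_t)\big\}\Big\}.$$

The minimum over $\alpha$ ranges over all actions. If the band is empty, we omit $f_t(\alpha_t)$.

### 6.3 Analysis

**Lemma 6.1.** *For all random choices, $C_t(x)$ and $W_t(x,\beta)$ are nonincreasing in $t$ and are at least $c(x)$. If $x$ is live, then $C_t(x)-\mu w(x)\le W_t(x,\beta)\le C_t(x)$.*

*Proof.* The last claim holds at $t=0$ because $\nu\le\mu$. It then follows from the updates, and so does monotonicity.

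We prove the lower bound by induction on the round and from the deepest windows upward. Lemmas 3.2 and 3.4 give $f_t(\alpha)\ge H_t(q,\alpha)\ge c(Y,q)$. Passing between $q$ and $\bar q$ changes $\mathrm{conn}$ by at most $12\nu w$. Finally, $c(Y_i,\beta)\le y_i(\beta)+12\rho$, and these $O(b)$ errors sum to at most $\nu w$. Hence $B_t(\beta)\ge c(Y,q)$. ∎

In the next two lemmas we condition on the offsets and on all entries deeper than $x$.

**Lemma 6.2.** *For every action $\alpha^*$ in the band,*
$$\sum_{t=1}^T\mathbb Ef_t(\alpha_t)\le\sum_{t=1}^TH_t(q,\alpha^*)+O(w/\ell^7).$$

*Proof.* By Lemma 6.1, $|r_t(j)|\le\mu w_j$ and $\sum_t|r_t(j)|\le2w_j$.

Let $\Phi_t$ be the minimum of $\mathbb E[\sum_{\tau\le t}g_\tau]+\Psi$ over distributions on the band. Let $\chi^\circ_j$ be the marginals of a minimizer of (2). They are positive, since $\chi\ln\chi$ has slope $-\infty$ at $0$.

The minimum of (2) is at least $\Phi_{t-1}+\mathbb E\hat f_t(\alpha_t)$. By first-order optimality, the value of (2) at a distribution with marginals $\chi_j$ exceeds the minimum by at least
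$$\sum_j\frac{w_j}\eta\Big(\chi_j\ln\frac{\chi_j}{\chi_j^\circ}-\chi_j+\chi_j^\circ\Big).\tag{3}$$

Put $\zeta_j=\eta r_t(j)/w_j$, so that $|\zeta_j|\le1/2$. The objective that defines $\Phi_t$ equals (2) plus $\sum_j(w_j/\eta)\chi_j(\zeta_j+\zeta_j^2)$. Add this term to (3), and minimize over each $\chi_j\ge0$ separately. The result is
$$\sum_j\frac{w_j}\eta\chi_j^\circ\big(1-e^{-\zeta_j-\zeta_j^2}\big)\ge\sum_j\chi_j^\circ r_t(j),$$
because $e^{-\zeta-\zeta^2}\le1-\zeta$ for $|\zeta|\le1/2$. Hence $\Phi_t\ge\Phi_{t-1}+\mathbb Ef_t(\alpha_t)$.

Let $N=\Gamma^{O(1)}$ bound the number of indices $j$. We have $\chi\ln(1/\chi)\le\chi\ln N+1/N$. Also $w_j\le2w$ and $\sum_jw_j\chi_j\le2w$. So $\Phi_0\ge-O(w\ell^3/\eta)$.

Evaluating the objective of $\Phi_T$ at $\alpha^*$ gives $\Phi_T\le\sum_tf_t(\alpha^*)+4\eta\mu w$. Finally, $\sum_t(f_t(\alpha^*)-H_t(q,\alpha^*))$ telescopes. It is at most the total weight of the live states of $\alpha^*$ that are not heavy, which is $O(\nu w)$. The claim follows from $\ell^3/\eta=\eta\mu=\ell^{-7}$. ∎

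**Lemma 6.3.** *Let $x=(Y,q)$ be live, let $\beta$ be a plan, and let $\alpha^*$ be an action. Then*
$$\mathbb E\sum_{t=1}^TW_t(x,\beta)\le\sum_{t=1}^TH_t(q,\alpha^*)+R$$
*with $R=w$. If $\alpha^*$ is in the band of $\beta$ and its connection term is at most $w$, the same holds with $R=O(w/\ell^7)$.*

*Proof.* For every action $\alpha$, Step 4 gives
$$C_t\le H_{t-1}(q,\alpha)+24\nu w.\tag{4}$$
Since $24\nu\le\mu/2$, we get $W_t(x,\beta)\le H_{t-1}(q,\alpha^*)$. Together with $W_1\le w$, this proves the first claim.

For the second claim, let $m_t$ be the minimum of $H_t(q,\cdot)$ over the band. It is nonnegative and nonincreasing, and $m_0\le3w$.

The action that attains $m_t$ provides an option for each child. So $\sum_i\omega_i(\beta)\le2w$, and the plan $\beta$ is considered. If a state $x'$ of this action is scored using $C_t$, its score is at most $W_t+\mu w(x')$. If it is not live, its score equals $W_t$. In the remaining case its score is at most $\nu(\omega_i(\beta)+w/b)$. Summing, we get
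$$B_t(\beta)\le m_t+\mu w+O(\nu w).$$

In the estimate of a plan, each term with $p_i<1$ is at most $w/Q$, and the variance is at most $2w^2/Q$. By Bernstein's inequality, the error exceeds $\nu w$ with probability $e^{-\Omega(\ell^4)}$. There are $2^{O(\ell^3)}$ plans, and Step 2 is skipped with probability at most $\nu$. So in each round, with probability at least $1-2\nu$,
$$C_t\le m_t+\mu w+O(\nu w).\tag{5}$$

Put $e_t=\max(0,\,C_t-\mu w-m_t)$. By (4), we always have $e_t\le m_{t-1}-m_t$. Moreover, $e_t=0$ unless $m_{t-1}-m_t\ge\mu w/2$, and this happens in at most $6/\mu$ rounds. When (5) holds, $e_t=O(\nu w)$. Therefore
$$\mathbb E\sum_te_t=O(\nu w/\mu)+O(\nu w)=O(w/\ell^7).$$
Since $m_t\le f_t(\alpha_t)$, the update gives $W_t(x,\beta)\le f_t(\alpha_t)+e_t$. Lemma 6.2 completes the proof. ∎

Let $U'(x)=\min_\beta W_T(x,\beta)$. For a two-interval frame, replace this by the sum of the corresponding values of its halves if that sum is smaller.

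**Theorem 6.4.** *For every state $x_0$, we always have $U'(x_0)\ge c(x_0)$, and*
$$\mathbb E\,U'(x_0)\le(1+O(a/\ell^2))\,c(x_0).$$

*Proof.* The lower bound follows from Lemmas 6.1 and 3.2.

Put $k=c(x_0)$ and take the forest of Lemma 5.1. Give each regular state the plan from part (c), and give every other state the plan $\bot$. The children of each internal state, with their plans, now form an action. At a regular state this action lies in the band. All these choices depend only on the offsets.

Sum Lemma 6.3 over the internal states. The terms of internal states other than roots cancel. Since $W_t\le P$ at the leaves and $W_T\le W_t$ at the roots, we get
$$T\,\mathbb E\,U'(x_0)\le T(1+O(\kappa))k+O(aDk/\ell^7)+aDk\,\ell^{O(1)}/b.$$
Divide by $T\ge D/\ell^5$. ∎

**Lemma 6.5.** *An entry $C_t$ or $W_t$ of depth $d$, together with the update of its own cell, needs at most $b\,\ell^{O(1)}$ entries of round $t$, all of depth $d+1$. It needs $\Gamma^{O(1)}$ entries of $P$ and of earlier rounds.*

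*Proof.* In Step 2, a cell of weight $w'$ for child $i$ is needed only if $\xi_i\le Qw'/(\nu w)$. By Lemma 4.2, there are $(w/w')\ell^{O(1)}$ such cells. There are $O(\ell^3)$ layouts, $O(b)$ children, and $O(\ell/\nu)$ heavy weights. So the expected number of cells needed is $b\,\ell^{O(1)}$. The skipping rule makes this a worst-case bound.

Step 3 and the function $\hat f_t$ each need only the heavy cells within $\rho$ of one plan. Such cells have side at least $\nu^2w/b=\rho$, so there are $O(1)$ of them for each window and weight. The value $f_t(\alpha_t)$ needs $O(b)$ further entries.

All other entries needed, including those that determine plans, belong to $P$ or to earlier rounds. They concern $\Gamma^{O(1)}$ states within two levels of the given one, and each state has $\Gamma^{O(1)}$ plans. ∎

## 7 Bootstrapping

We now iterate Theorem 6.4. The starting point is the following result.

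**Theorem 7.1 (proven in [9]).** *There is a randomized algorithm that, given $m$-node forests and a real parameter $0<\delta<1$, outputs a $(\log m)^{O(1/\delta)}$-approximation of their tree edit distance in time $O(m^{1+\delta})$, with high probability.*

As noted in [9], $\delta$ may tend to zero. Forests of unequal sizes can be padded with isolated nodes. Adding the size difference to the resulting distance loses at most a factor $3$.

**Lemma 7.2.** *There is a random function that is a $2^{O(\ell^2)}$-estimator with probability at least $1-n^{-2}$, and whose entries of depth $d$ can be evaluated in time $n_d\,n^{O(1/\ell)}$. Within the same additional time per entry, any function between $c$ and $ac$ can be turned into an $a$-estimator.*

*Proof.* We begin with the second claim. Round the function down, and take its minimum with $|Y|+|q(Y)|$ and with the result of the following dynamic program.

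Divide $Y$ recursively into children with a fixed layout. Allow only shifts within $\log n$ of the shift of $q$ at the left end of the enclosing interval of $Y$. Solve depth $D$ by brute force. At the other depths, minimize the sum of the children's values over all assignments. By Lemma 3.4, the result is at least $c$. By (V1) and (V2), it equals $c$ when $c\le\log n$. The time is $n_d(\log n)^{O(b)}$.

For the first claim, if $|q(Y)|>3|Y|$, then $|Y|+|q(Y)|$ is a $2$-approximation. Otherwise, form the two forests of the nodes contained in $Y$ and in $q(Y)$. Let $c'$ be twice their distance plus the number of remaining parentheses. This is the least cost of a matching that need not respect the intervals. So $c'\le c$, with equality when $Y$ has one interval.

For two intervals, let $z_1=|q(I)|-|I|$ for the first interval $I$. A monotone matching can cross between the intervals in only one direction. Counting positions in $I$ and $q(I)$ shows that an optimal one does so at most $c'+|z_1|$ times. Dropping the pairs involved gives
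$$c\le5c'+4|z_1|\le9c.$$

It remains to approximate $c'$. If the forests have fewer than $n^{1/\ell}$ nodes, use an exact polynomial algorithm. Otherwise use Theorem 7.1 with $\delta=1/\ell$, scaled to give an upper bound. The median of $O(\log n)$ runs permits a union bound over all states. ∎

**Theorem 7.3.** *There is a randomized algorithm that runs in time $n^{1+O(\log\log\log n/\log\log n)}$ and, with probability at least $1-1/n$, outputs a number between $\mathsf{ted}(F,G)$ and $(1+1/\log\log n)\,\mathsf{ted}(F,G)$.*

*Proof.* **Accuracy.** Given an $a$-estimator, a *phase* takes the minimum of $O(\log n)$ independent copies of $U'$ and applies the second part of Lemma 7.2. Apply Markov's inequality to $U'-c\ge0$, using Theorem 6.4, and take a union bound over all states. The result is a $(1+O(a/\ell^2))$-estimator with probability at least $1-n^{-2}$.

Starting from $a=2^{O(\ell^2)}$, we reach $a\le1+1/\ell$ after $O(\ell^2)$ phases. We output half of the final estimate for the state that consists of all of $F$ and all of $G$.

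**Number of entries.** Entries are evaluated on demand and stored. Order the tables by phase, and within a phase as $P_0,\dots,P_{T-1}$, then $P$, then rounds $0,\dots,T$, then the new estimator. This gives $S=O(\ell^2T)$ stages.

By Lemma 6.5 and the definition of $P_t$, an evaluation makes $\Gamma^{O(1)}$ calls to earlier stages and $b\,\ell^{O(1)}$ calls to its own stage. Calls of the second kind increase the depth, and no call decreases it. So a chain of calls that ends at depth $d$ has at most $S$ steps of the first kind and at most $d$ of the second. The number of entries evaluated at depth $d$ is therefore at most
$$2^{d+S+1}\big(b\,\ell^{O(1)}\big)^d\,\Gamma^{O(S)}\le b^d\,\ell^{O(D)}\,2^{O(\ell^5T)}=b^d\,n^{O(\log\ell/\ell)}.$$

**Work per entry.** Preprocess the points $(v^-,v^+)$ of $G$ for orthogonal range counting, in time $\widetilde O(n)$. Then each penalty, each count $\mathrm{br}$, each test of liveness, and each test of (T4) takes time $n_d\,\mathrm{polylog}\,n$. There are only $\Gamma^{O(b)}\le n^{1/\ell}$ assignments, splices, and actions, so we enumerate them. All table values are rationals with $\mathrm{polylog}\,n$ bits.

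We solve the convex program (2) to additive error $n^{-10}$ by the ellipsoid method, in time $\Gamma^{O(b)}$. By (3), the resulting marginals are within $n^{-4}$ of the exact ones. So the inequality $\Phi_t\ge\Phi_{t-1}+\mathbb Ef_t(\alpha_t)$ loses at most $w/n$, which does not affect Lemma 6.2. Drawing each random number with $O(\log n)$ bits changes the success probability by at most $n^{-2}$.

Thus an entry of depth $d$ takes time $n_d\,n^{O(1/\ell)}$ apart from its calls. Since $b^dn_d\le bn$, the total time is $n^{1+O(\log\ell/\ell)}$. ∎

## 8 Conclusion and Open Problems

Tree edit distance can be approximated within $1+o(1)$ in almost linear time, although the best known exact algorithm is much slower than for strings. Our bound is asymptotic, and the parameters make the algorithm impractical. Several questions remain.

- *Can the factor $1+\epsilon$ be achieved in time $n\,\mathrm{poly}(\log n,1/\epsilon)$?*
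- *Our algorithm estimates the distance. Can an edit sequence of this length be found in the same time?*
- *Does the result extend to operations whose costs depend on the labels?*
- *Does it extend to Dyck edit distance, where the nesting is not given in the input? A constant factor is known there in subquadratic time [14].*
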